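\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\ORD}{\operatorname{ORD}}
\newcommand{\Sat}{\operatorname{Sat}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\zs}{0^\#}
\renewcommand{\qedsymbol}{$\dashv$}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{definition}{Definition}
\newtheorem*{claim}{Claim}
\newtheorem*{remark}{Remark}
\newtheorem*{questions}{Questions}

\begin{document}

\begin{center}
{\Large\bf THE GENERICITY OF $\zs$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip20pt

This note shows that if $\zs$ exists, then the universe can be reached from $L$ in three steps: force with a class, pass to a definable substructure, and force with a class again. In particular, tame class forcing can add $\zs$ to an inner model which lacks it. The middle step uses a class which is generic but not strictly generic over $L$. Friedman [95] discovered such classes. We strengthen his example and answer both of the questions with which his paper ends.

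We work in G\"odel--Bernays class theory with Global Choice. We assume that $\zs$ exists and that the satisfaction relation $\Sat\lan V,A\ran$ exists for every class $A$. The last assumption is a theorem of Morse--Kelley class theory. It allows us to define classes by first-order recursions of length $\omega+\omega$. Definitions may always use set parameters.

\begin{definition}[after Friedman {[95]}]
A pair $\lan M,A\ran$ with $A\subseteq M$ is a {\it ground model} if $M$ is the least inner model such that $\lan M,A\ran\models ZFC$. A forcing definable over $\lan M,A\ran$ is {\it tame} if its forcing relation is definable there, formula by formula, and it forces $ZFC$ with predicates for $M$, $A$ and the generic. A filter $G$ on a tame forcing which meets all dense classes definable over $\lan M,A\ran$ is {\it literally generic} over $\lan M,A\ran$. A set or class $S$ is {\it generic} over $M$ if it is definable over $\lan M[G],A,G\ran$ for some such $A$ and $G$. It is {\it strictly generic} over $M$ if these can be chosen with $G$ definable over $\lan M[S],A,S\ran$.
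\end{definition}

\begin{theorem}\label{main}
There is a class $S\subseteq\ORD$ with the following properties.
\begin{itemize}
\item[(a)] $S$ is generic over $L$, and every real of $L[S]$ is constructible.
\item[(b)] $V=L[S][\zs]=L[S][G]$, where $G$ is literally generic over $\lan L[S],S\ran$ and definable over $\lan V,S\ran$. Thus $\zs$ is strictly generic over $L[S]$.
\item[(c)] $S$ is not strictly generic over $L$, nor over any $L[a]$ where $a$ is a set of ordinals and $\zs\notin L[a]$.
\end{itemize}
\end{theorem}

Theorem 6 of Friedman [95] gives a class which is generic but not strictly generic over $L$, and his Theorem 2 codes it by a real $R<_L\zs$. That class is definable over $L[R]$, so it fails (c). No real can satisfy both (a) and (c), as $R$ is trivially strictly generic over $L[R]$. The natural strengthening for reals is the one in his Question (a): is there a nonconstructible $R\in L[\zs]$ which is strictly generic over no $L[S]$ omitting $R$? We show that there is not.

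\begin{theorem}\label{reals}
For every nonconstructible real $R$ there is a class $S$, generic over $L$, such that $R\notin L[S]$, $V=L[S][R]$ and $R$ is strictly generic over $L[S]$.
\end{theorem}

His Question (b) asks whether $R$ must be generic over $L$ if it is strictly generic over $L[S]$ for some $S$ generic over $L$. Two related problems are also settled. One is the weak form of the Genericity Conjecture, left open in Friedman [94]: if $R\notin L$ and $\zs\notin L[R]$, then $R$ is generic over some inner model omitting $R$. The other is whether $\zs$ is generic over a proper inner model of $L[\zs]$; see Friedman [00], and Dowd [22], where it is reported as open.

\begin{corollary}
Questions (a) and (b) of Friedman [95] have negative answers. The weak Genericity Conjecture holds, with one inner model serving for all $R$. And $L[\zs]$ is a tame class-generic extension of a proper inner model.
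\end{corollary}

\begin{proof}
Theorem \ref{reals} answers (a). It answers (b) when applied to $\zs$, or to the nongeneric real below $\zs$ of Friedman [94]. Every set is generic over the model $L[S]$ of Theorem \ref{main}, which omits all nonconstructible reals. Finally, if $A$ is amenable to $L[\zs]$ then by reflection so is $\Sat\lan L[\zs],A\ran$. So $L[\zs]$ with its amenable classes satisfies our axioms, and Theorem \ref{main} applies there.
\end{proof}

The closest earlier results are these. Friedman [12] showed that $V$ is class-generic over its stable core, but that model contains $\zs$. Stanley [98] obtained $\zs$ by a different, ``invisible'', kind of class genericity. Other intermediate models which are not generic extensions appear in Hamkins--Reitz [17] and Antos--Friedman--Gitman [21].

Our proof borrows several ideas. Forcing with infinitary sentences modulo a theory goes back to Vop\v enka and Bukovsk\'y, and is used in Friedman [12]. Lemma \ref{approx} is the usual way to build Reverse Easton generics from $\zs$; see Friedman [00]. Lemma \ref{retag} is a retagging lemma in the style of Steel [78]. The use of infinitely many power sets above $\ORD$ was suggested by the work of Anderson [08] and Reimann--Slaman [18] on reals which are generic or random relative to some parameter.

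We begin with the obstacles to genericity. Part (a) below is the argument of Friedman [94] and the rest is standard. Part (c) shows that $S$ must be a proper class in Theorems \ref{main} and \ref{reals}.

\begin{proposition}\label{tarski}
(a) If $G$ is literally generic over $\lan M,A\ran$, then $\Sat\lan M[G],A,G\ran$ is definable from $G$ and $\Sat\lan M,A\ran$. Hence $\Sat\lan M,A\ran$ is not definable over $\lan M[G],A,G\ran$.

(b) Let $a$ be a set of ordinals with $\zs\notin L[a]$. Then $a^\#$ exists and belongs to $L[a,\zs]$. If $A$ is amenable to $L[a]$, then $A$ and $\Sat\lan L[a],A\ran$ are definable over $L[a^\#]$.

(c) $\zs$ is not generic over any such $L[a]$.
\end{proposition}

\begin{proof}
(a) A sentence holds in the extension iff some $p\in G$ forces it, and the forcing relation can be read uniformly from $\Sat\lan M,A\ran$. Now apply Tarski's theorem.

(b) Work in $L[a,\zs]$ and let $\lambda$ be a singular cardinal above $\sup a$. If $a^\#$ did not exist, the Covering Lemma relative to $a$ would make $\lambda$ singular in $L[a]$. The Covering Lemma inside $L[a]$ would then make $\lambda$ singular in $L$. But $\lambda$ is a Silver indiscernible.

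For each limit $a$-indiscernible $j$, write $A\cap L_j[a]=t(\vec u,j,\vec w)$, where $t$ is a Skolem term and $\vec u<j<\vec w$ are $a$-indiscernibles. The choice of $\vec w$ is irrelevant. By pressing down, the same $t,\vec u$ work for unboundedly many $j$. By indiscernibility they work for all $a$-indiscernibles $j>\vec u$. This defines $A$ over $L[a^\#]$. The same applies to $\Sat\lan L[a],A\ran$, which is amenable by reflection.

(c) If $\zs\in L[a][G]$ then $a^\#\in L[a][G]$, and (b) contradicts (a).
\end{proof}

Here is the plan. The forcing over $L[S]$ will be the Lindenbaum algebra of a theory $T$ of infinitary sentences about a real. This theory is generated by generic promises of the form ``if $\alpha$ is an indiscernible then $\varphi_\alpha$'', where $\varphi_\alpha$ may be far too large to be a set. For $\zs$ to satisfy $T$, only the $\varphi_\alpha$ with $\alpha$ an actual indiscernible need be true. The gaps between indiscernibles leave room to make the sequence of promises generic over $L$. We use the promises at indiscernibles to make $\zs$ generic over $\lan L[S],S\ran$.

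Let $I=\{i_\gamma\mid\gamma\in\ORD\}$ be the Silver indiscernibles, let $i^*$ be the successor of $i$ in $I$, and write $\infty$ for $\ORD$.

Define a Reverse Easton iteration $Q$ in $L$ as follows. Its first step is trivial for Theorem \ref{main} and is tree-Hechler forcing for Theorem \ref{reals}. Fix a generic $g$ for this step. At each $L$-inaccessible $\alpha$, the generic chooses between doing nothing and adding a Cohen function $\alpha\to\alpha$. The latter is done with $C(\alpha)=\alpha^{<\alpha}$, as computed in the current extension. All other steps are trivial.

We use the standard facts about such iterations (Friedman [00]). For $i\in I$, the forcing $Q(<i)$ is $i$-cc and keeps $i$ inaccessible, and the part of $Q$ after stage $i$ is $\le i$-closed. We take the conditions of $Q(<i)*C(i)$ to lie in $L_i$. The class forcing $Q*C(\infty)$ is tame over every ground model $\lan L,A\ran$, and adds no reals after its first step.

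An {\it approximation} of {\it height} $i\in I$ is a $Q(\le i)$-generic $h$ over $L$ which begins with $g$. Approximations are ordered by end-extension. If $h$ adds a Cohen function at its height, we call that function $c_h$. Approximations of height $i_0$ exist with either choice at $i_0$, as there are only countably many dense sets to meet.

\begin{lemma}\label{approx}
(a) An approximation $h$ of height $i$ extends to one of height $i^*$ which does nothing at $i^*$. If $s\in L[h]$ is a sequence of fewer than $i^*$ ordinals below $i^*$, then $h$ also extends to an approximation $h'$ of height $i^*$ with $s\subseteq c_{h'}$.

(b) Let $H$ be the union of a chain of approximations whose heights increase to $\lambda\le\infty$. Then $H$ is $Q(<\lambda)$-generic over $L$. If the $c_h$ for $h$ in the chain are defined and form a chain with union $c$, then $(H,c)$ is $Q(<\lambda)*C(\lambda)$-generic over $L$. For $\lambda=\infty$, all $L$-amenable dense classes are met.
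\end{lemma}

\begin{proof}
(a) Let $X_n$ consist of the dense subsets of $Q(\le i^*)$ definable in $L$ from ordinals $\le i$ and the next $n$ indiscernibles. Then $X_n$ is constructible and has $L$-cardinality at most $i$, and every constructible dense set lies in some $X_n$. The quotient forcing is $\le i$-closed in $L[h]$. Start with a condition making the desired choice at $i^*$, and descend in $\omega$ steps, meeting all members of $X_n$ at step $n$.

(b) Let $D$ be constructible and dense in the forcing at $\lambda<\infty$. Write $D=t(\vec u,\lambda,\vec w)$ with indiscernibles $\vec u<\lambda<\vec w$. For $i\in I$ between $\vec u$ and $\lambda$, the set $D\cap L_i=t(\vec u,i,\vec w)$ is dense in the corresponding forcing at $i$. So it is met by a member of the chain. For $\lambda=\infty$ use the representation of amenable classes from Proposition \ref{tarski}(b).
\end{proof}

Next we extend $L$ beyond $\infty$. For $i\in I$ let $\nu_i>i$ be least such that $L_{\nu_i}\models ZFC$ and $L_{\nu_i}$ is closed under constructible sequences of length $<i$. By collapsing a suitable elementary submodel of $L_{i^*}$, we see that $\nu_i$ exists and has $L$-cardinality $i$. Let $e_i:i\to L_{\nu_i}$ be the $L$-least bijection. For $i<j$ in $I$ there is an elementary embedding $L\to L$ with critical point $i$ which sends $i$ to $j$. Its restriction to $L_{\nu_i}$ is the map $e_i(\xi)\mapsto e_j(\xi)$.

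Let $N_0$ be the direct limit of these maps, and let $e(\xi)$ be the common image of the $e_i(\xi)$. We write $\infty$ for the common image of the ordinals $i$, and identify $L$ with the $L_\infty$ of $N_0$. This identification and the satisfaction relation of $N_0$ are coded by an $L$-amenable class $A_0$. For each $\beta\in\ORD$ we have $e\restriction\beta\in N_0$, as it is the image of $e_i\restriction\beta$ for $i>\beta$.

Let $H$ be the union of a chain of approximations of unbounded height, and put $M=L[H]$. The embeddings lift to the models $N_i=L_{\nu_i}[H(<i)]$, with direct limit $N=N_0[H]$. This is a model of $ZFC$ in which $\infty$ is inaccessible and $V_\infty=M$. Its elements are the values $e(\xi)^H$, and the image of $N_i$ consists of those with $\xi<i$. We say that an approximation $h$ {\it forces} a statement about $N$ if some condition in $h$ forces it over $N_0$. The statements true in $N$ are those forced by some $h\subseteq H$. So satisfaction for $N$ is definable over $\lan M,A_0,H\ran$.

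A {\it sentence} is built from atoms $v_n$, $n\in\omega$, by negation and by disjunction of arbitrary sets. The other connectives are abbreviations. A real $x$ satisfies $v_n$ iff $n\in x$. Write $Z\vdash\psi$ if, after the sentences involved are made countable by forcing, every real satisfying all members of $Z$ satisfies $\psi$. This relation obeys the usual rules of infinitary propositional logic. By $\Pi^1_1$ absoluteness, if $Z\vdash\psi$ holds in a transitive set model of $ZFC$, then every real of $V$ satisfying $Z$ satisfies $\psi$.

Working in $N$, let $B_0$ be the set of sentences which belong to $M$, and let
$$B_{\xi+1}=B_\xi\cup\{\neg\varphi\mid\varphi\in B_\xi\}\cup\{\textstyle\bigvee Z\mid Z\subseteq B_\xi\}.$$
Take unions at limits, and put $B=B_{\omega+\omega}$. The {\it level} of $\varphi\in B$ is the least $\xi$ with $\varphi\in B_\xi$. For $\xi\in\ORD$, let $b_\xi$ be $e(\xi)^H$ if this belongs to $B$, and a fixed tautology in $B_0$ otherwise. From now on $\vdash$ is computed in $N$.

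Back in $V$, call a member of $B_0$ {\it true} if $\zs$ satisfies it. Extend this to $B$ by recursion on levels, with the usual clauses for $\neg$ and $\bigvee$.

\begin{lemma}\label{sound}
Suppose that $Z\in N$ consists of true members of $B$, that $\psi\in B$, and that $Z\vdash\psi$. Then $\psi$ is true.
\end{lemma}

\begin{proof}
Choose $i\in I$ so that $Z$ and $\psi$ lie in the image of $N_i$, and so that whenever $\xi<i$ and $b_\xi$ is a true disjunction, it has a true disjunct $b_\zeta$ with $\zeta<i$. This is possible as $I$ is closed and unbounded. By induction on levels, $\zs$ satisfies a member of $B^{N_i}$ iff its image in $N$ is true. Now apply the soundness of $\vdash$ in $N_i$ to the preimages of $Z$ and $\psi$.
\end{proof}

The truth of $b_\xi$ depends on all of $H$. The next lemma lets us secure it at a bounded stage.

\begin{lemma}\label{typical}
There are a relation $h\Vdash^*\xi$, preserved under extension of $h$, and an $\ORD$-indexed family of dense classes of approximations, with the following property. If $H$ has an initial segment in each of these classes, then $b_\xi$ is true iff $h\Vdash^*\xi$ for some $h\subseteq H$.
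\end{lemma}

\begin{proof}
For $h\Vdash^*\xi$ we require that $h$ force a value $\ell$ for the level of $b_\xi$, and we proceed by recursion on $\ell$. If $\ell=0$, we require that $h$ force $b_\xi=\dot\sigma$, for a name $\dot\sigma$ in the forcing below the height of $h$ whose value under $h$ is satisfied by $\zs$. If $\ell>0$, we require that for some $\zeta$ one of the following holds:
\begin{itemize}
\item[(i)] $h$ forces that $b_\xi$ is a disjunction having $b_\zeta$ as a disjunct, and $h\Vdash^*\zeta$;
\item[(ii)] $h$ forces $b_\xi=\neg b_\zeta$, and no $h'\supseteq h$ has $h'\Vdash^*\zeta$.
\end{itemize}
In both cases $b_\zeta$ is forced to have level $<\ell$, so the recursion is legitimate. The $\zeta$-th dense class consists of those $h$ such that either $h\Vdash^*\zeta$ or no $h'\supseteq h$ has $h'\Vdash^*\zeta$.

The equivalence follows by induction on levels. For level $0$ and for disjunctions it is immediate. If $b_\zeta$ is false, then no $h\subseteq H$ has $h\Vdash^*\zeta$. As $H$ meets the $\zeta$-th class, (ii) then holds for $\neg b_\zeta$ and all long enough $h\subseteq H$. Conversely, if (ii) holds for some $h\subseteq H$, then $b_\zeta$ is false by induction.
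\end{proof}

We add more dense classes to this family. For each $\beta$ and each $X\subseteq\beta$, take the class of approximations $h$ such that for some $\eta$, the height of $h$ exceeds $i_{\eta+\beta}$ and
\begin{equation}\label{code}
\gamma\in X\iff h\text{ adds a Cohen function at }i_{\eta+\gamma+1}\qquad(\gamma<\beta).
\end{equation}
It is dense by Lemma \ref{approx}, doing nothing at limit indiscernibles. Call $H$ {\it typical} if it has an initial segment in every class of the enlarged family. By Lemma \ref{approx} again, every approximation extends to a typical $H$.

We need sentences which locate the indiscernibles. Fix $\alpha$, and consider the Skolem terms for $L$ in constants $x_\delta$, $\delta<\alpha+\omega$. When $x_\delta$ is read as $i_\delta$, their values make up the transitive set $L_{i_{\alpha+\omega}}$. For terms $u,w$, a single bit of $\zs$ tells whether the value of $u$ belongs to that of $w$. Let $[u\in w]$ be the corresponding atom. By recursion on $\beta\le\alpha$, let $[w=\beta]$ be
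$$\bigwedge_u\Big([u\in w]\to\bigvee_{\delta<\beta}[u=\delta]\Big)\wedge\bigwedge_{\delta<\beta}\bigvee_u\big([u\in w]\wedge[u=\delta]\big).$$
This is true iff $w$ has value $\beta$. For $\gamma\le\alpha$ let $\iota_{\gamma,\alpha}$ be $[x_\gamma=\alpha]$, and let $\iota_\alpha=\bigvee_{\gamma\le\alpha}\iota_{\gamma,\alpha}$. These sentences are uniformly definable over $L$. Moreover $\iota_{\gamma,\alpha}$ is true iff $i_\gamma=\alpha$, and $\iota_\alpha$ is true iff $\alpha\in I$.

Now we define the forcing which adds $T$. In $N$, let $K$ consist of all sequences $p$ from $B$ of length $|p|<\infty$, ordered by end-extension. Put
$$\Phi(p)=\{\iota_\alpha\to p(\alpha)\mid\alpha<|p|\},\qquad\Th_\xi(p)=\{\psi\in B_\xi\mid\Phi(p)\vdash\psi\}.$$
Write $p\equiv_\xi p'$ if $|p|=|p'|$ and $\Th_\xi(p)=\Th_\xi(p')$.

Consider first-order formulas in the language $\{\in,H,T\}$, with constants for the elements of $M$, built with $\neg,\wedge,\exists$. In $N$ define $p\Vdash\varphi$ as follows.
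\begin{itemize}
\item $p\Vdash T(a)$ iff $a\in\Th_0(p)$. The other atomic statements are forced iff they hold in $\lan M,H\ran$.
\item $p\Vdash\varphi\wedge\psi$ iff $p$ forces both.
\item $p\Vdash\exists x\,\varphi(x)$ iff $p\Vdash\varphi(a)$ for some $a\in M$.
\item $p\Vdash\neg\varphi$ iff no $q\supseteq p$ forces $\varphi$.
\end{itemize}
This relation is preserved under extension of $p$.

\begin{lemma}[Retagging]\label{retag}
(a) Suppose $\xi\le\omega$, $p\equiv_{\xi+2}p'$ and $q\supseteq p$. Let $q'$ be the extension of $p'$ to length $|q|$ in which every new entry is $\theta=\bigwedge\Th_\xi(q)$. Then $q'\equiv_\xi q$.

(b) If $\varphi$ has at most $k$ negations and $p\equiv_{2k}p'$, then $p\Vdash\varphi$ iff $p'\Vdash\varphi$.
\end{lemma}

\begin{proof}
(a) Note that $\theta\in B$, so $q'\in K$. Let $\iota=\bigvee\{\iota_\alpha\mid|p|\le\alpha<|q|\}\in B_0$.

Suppose $\psi\in\Th_\xi(q)$. Each member of $\Phi(q)\setminus\Phi(p)$ follows from $\neg\iota$, so $\Phi(p)\vdash\iota\vee\psi$. This sentence lies in $B_{\xi+1}$, so $\Phi(p')\vdash\iota\vee\psi$. Also $\Phi(q')\vdash\iota\to\theta$ and $\theta\vdash\psi$. Hence $\Phi(q')\vdash\psi$.

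Conversely suppose $\psi\in\Th_\xi(q')$. Each member of $\Phi(q')\setminus\Phi(p')$ follows from $\theta$, so
$$\Phi(p')\vdash\bigvee\big(\{\neg\varphi\mid\varphi\in\Th_\xi(q)\}\cup\{\psi\}\big).$$
This sentence lies in $B_{\xi+2}$. So it follows from $\Phi(p)$, and therefore from $\Phi(q)$. Hence $\Phi(q)\vdash\psi$.

(b) Use induction on $\varphi$. Only negation needs an argument. If $p\equiv_{2k+2}p'$ and some $q\supseteq p$ forces a formula with at most $k$ negations, then by (a) and induction so does some $q'\supseteq p'$. The situation is symmetric in $p$ and $p'$.
\end{proof}

\begin{definition}
A condition $p\in K$ is {\it correct} if $p(i)$ is true for all $i\in I\cap|p|$. Equivalently, all members of $\Phi(p)$ are true. A {\it request} is a sequence $\chi=\lan\chi_n\mid n\in\omega\ran\in M$ of first-order formulas as above, each with one free variable. Write $q\Vdash\chi(\sigma)$ if $q\Vdash\chi_n(\sigma)$ for some $n$. We say that $q$ {\it settles} $\chi$ with {\it witness} $\tau\in B_0$ if either
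\begin{itemize}
\item[(i)] $q\Vdash\chi(\tau)$, or
\item[(ii)] whenever $r\supseteq q$, $\sigma\in B_0$ and $r\Vdash\chi(\sigma)$, we have $\Phi(r)\vdash\neg(\sigma\wedge\tau)$.
\end{itemize}
\end{definition}

Settling is a first-order property in $N$, whereas correctness refers to $\zs$. The next lemma is the main point of the proof.

\begin{lemma}\label{settle}
If $p$ is correct and $\chi$ is a request, then some correct $q\supseteq p$ settles $\chi$ with a true witness.
\end{lemma}

\begin{proof}
In $N$ put $\theta(r)=\bigwedge\Th_\omega(r)$ for $r\in K$, and let
$$E=\bigvee\{\sigma\wedge\theta(r)\mid r\supseteq p,\ \sigma\in B_0,\ r\Vdash\chi(\sigma)\}.$$
The disjuncts all lie in $B_{\omega+5}$, so $E$ and $\neg E$ belong to $B$.

Suppose $E$ is true, and take a true disjunct $\sigma\wedge\theta(r)$, where $r\supseteq p$ and $r\Vdash\chi(\sigma)$. Extend $p$ to $q$ of length $|r|$, making every new entry $\theta(r)$. Then $q$ is correct. By Lemma \ref{retag}(a) with $p'=p$ we have $q\equiv_\omega r$. By Lemma \ref{retag}(b), $q\Vdash\chi(\sigma)$. So (i) holds with the true witness $\sigma$.

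Suppose $E$ is false. Take $i\in I$ with $i\ge|p|$ and extend $p$ to $q$ of length $i+1$, making every new entry $\neg E$. Again $q$ is correct. Let $r\supseteq q$ and $\sigma\in B_0$ be such that $r\Vdash\chi(\sigma)$. Then $\Phi(r)\vdash\theta(r)$, so $\Phi(r)\vdash\sigma\to E$. But $\iota_i\to\neg E$ belongs to $\Phi(r)$. Thus $\Phi(r)\vdash\neg(\sigma\wedge\iota_i)$, and (ii) holds with the true witness $\iota_i$.
\end{proof}

For a sequence of ordinals $s\in M$, put $p_s=\lan b_{s(\alpha)}\mid\alpha<|s|\ran$. This belongs to $K$, since $N_0$ contains each $e\restriction\beta$. Every extension of $p_s$ in $K$ has the form $p_t$ for some $t\supseteq s$ in $M$. Indeed, it is the image of a sequence of length $<i$ in some $N_i$, and indices for the entries of that sequence can be chosen in $M$ using $e_i$ and $H(<i)$.

\begin{lemma}\label{build}
There are a typical $H$ and a function $c:\ORD\to\ORD$ such that:
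\begin{itemize}
\item[(a)] $(H,c)$ is literally generic over $\lan L,A_0\ran$ for $Q*C(\infty)$;
\item[(b)] every $p_{c\restriction\alpha}$ is correct;
\item[(c)] every request is settled, with a true witness, by some $p_{c\restriction\alpha}$.
\end{itemize}
\end{lemma}

\begin{proof}
Call an approximation $h$ of height $i$ {\it good} if $c_h$ is defined and $h\Vdash^*c_h(j)$ for all $j\in I\cap i$. We build a chain $\lan h_\eta\mid\eta\in\ORD\ran$ of good approximations whose functions $c_{h_\eta}$ also form a chain. Start with any approximation of height $i_0$ which adds a Cohen function there. At a limit stage, take the union and put the union of the $c_{h_\eta}$ on top. By Lemma \ref{approx}(b) and the monotonicity of $\Vdash^*$, this is a good approximation.

List the dense classes defining typicality as $\lan D_\eta\mid\eta\in\ORD\ran$. Also list all sets so that each appears unboundedly often. Let $h=h_\eta$ and let $\chi$ be the $\eta$-th set.

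\begin{claim}
There is a good $h''$, properly extending $h$, with $c_{h''}\supseteq c_h$ and with an initial segment in $D_\eta$. If $\chi$ is a request in $L[h]$, we can also arrange that $h''$ forces ``$p_s$ settles $\chi$ with witness $\tau$'', for some $s\subseteq c_{h''}$ and some sentence $\tau$ satisfied by $\zs$. Here $s,\tau,\chi$ are given by names in the forcing below the height of $h''$.
\end{claim}

\begin{proof}[Proof of Claim]
Extend $h$ to an auxiliary typical $H'$, and compute $N$, $K$ and the $b_\xi$ from $H'$. By Lemma \ref{typical}, $p_{c_h}$ is correct. If $\chi$ is a request in $L[h]$, Lemma \ref{settle} gives $s\supseteq c_h$ in $L[H']$ such that $p_s$ is correct and settles $\chi$ with a true witness $\tau$. Otherwise let $s=c_h$ and ignore the demands concerning $\chi$ and $\tau$. Fix also $\xi_0$ such that $b_{\xi_0}$ is true.

Take $h'$ with $h\subseteq h'\subseteq H'$, of height $j$ so large that:
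\begin{itemize}
\item $s,\tau,\chi$ have $Q(<j)$-names, and $\xi_0$, $|s|$ and the values of $s$ are below $j$;
\item $h'$ has an initial segment in $D_\eta$;
\item $h'$ forces that $p_s$ settles $\chi$ with witness $\tau$;
\item $h'\Vdash^*\xi_0$, and $h'\Vdash^*s(i)$ for all $i\in I\cap|s|$.
\end{itemize}
These are set-many demands, each satisfied by all long enough initial segments of $H'$. Extend $s$ to length $j+1$ with the constant value $\xi_0$. By Lemma \ref{approx}(a) there is $h''\supseteq h'$ of height $j^*$ such that $c_{h''}$ extends this sequence. No indiscernible lies strictly between $j$ and $j^*$, so $h''$ is good.
\end{proof}

The Claim does not mention $H'$. So we may let $h_{\eta+1}$ be the least such $h''$ in a global well-ordering. Put $H=\bigcup_\eta h_\eta$ and $c=\bigcup_\eta c_{h_\eta}$. Then $H$ is typical. Part (a) follows from Lemma \ref{approx}(b), and part (b) from Lemma \ref{typical}. Each request lies in $L[h_\eta]$ for all large $\eta$, so it is treated at some stage. What is forced at that stage holds in $N_0[H]$, which gives (c).
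\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Take $H,c$ from Lemma \ref{build}, with the first step of $Q$ trivial. Let
$$T=\bigcup_{\alpha\in\ORD}\Th_0(p_{c\restriction\alpha})\subseteq B_0.$$
By Lemma \ref{sound}, every member of $T$ is true. Let $S\subseteq\ORD$ code $H$ on the even ordinals, using $<_L$, and $T$ on the odd ordinals, using the canonical well-ordering of $L[H]$.

(a) $S$ is definable over $\lan M,A_0,H,c\ran$, a literally generic extension of $\lan L,A_0\ran$. So $S$ is generic over $L$, $L[S]=M$, and $\lan M,S\ran$ is a ground model. The reals of $M$ are those of $L[g]=L$.

(b) If $D\in N$ is dense in $K$, then $\{s\mid p_s\in D\}$ is dense in $C(\infty)$ and definable over $\lan M,A_0,H\ran$. So some $p_{c\restriction\alpha}$ lies in $D$. The usual induction now gives
\begin{equation}\label{truth}
\lan M,H,T\ran\models\varphi\iff p_{c\restriction\alpha}\Vdash\varphi\text{ for some }\alpha.
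\end{equation}

Let $P=\{\sigma\in B_0\mid\neg\sigma\notin T\}$, with $\sigma\le\tau$ iff $(\sigma\to\tau)\in T$. This is definable over $\lan M,S\ran$. Two conditions $\sigma,\tau$ are incompatible iff $\neg(\sigma\wedge\tau)\in T$. By Replacement, each subset of $T$ which belongs to $M$ is contained in a single $\Th_0(p_{c\restriction\alpha})$, so its consequences in $B_0$ belong to $T$. Thus $B_0$ modulo $T$ is a Boolean algebra in which each $Z\in M$ has supremum $\bigvee Z$. Boolean values of atomic statements can therefore be defined by the usual recursion. It follows that the Definability and Truth Lemmas hold for $P$, with no assumption of tameness (see Holy et al.\ [16]).

Let $G$ be the class of true members of $B_0$. Since the members of $T$ are true, $G$ is a filter on $P$. It is definable over $\lan V,S\ran$ from $\zs$.

\begin{claim}
Suppose that $\chi$ is a request and that $\chi_n$ defines $Y_n\subseteq P$ over $\lan M,H,T\ran$. Then either $G$ meets $\bigcup_nY_n$, or some $\tau\in G$ is incompatible with every member of $\bigcup_nY_n$.
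\end{claim}

\begin{proof}[Proof of Claim]
Let $q=p_{c\restriction\alpha}$ settle $\chi$ with true witness $\tau$. In case (i), $\tau\in G\cap\bigcup_nY_n$ by (\ref{truth}). In case (ii), let $\sigma\in Y_n$. By (\ref{truth}), some $r=p_{c\restriction\beta}\supseteq q$ forces $\chi_n(\sigma)$. Then $\Phi(r)\vdash\neg(\sigma\wedge\tau)$, so $\neg(\sigma\wedge\tau)\in T$.
\end{proof}

In particular $G$ meets every dense class definable over $\lan M,S\ran$.

We show next that $V=M[G]$. Given a set $y$, enumerate the transitive closure of $\{y\}$ as $\lan y_\delta\mid\delta<\beta\ran$, in order of rank. Code the relation $y_\gamma\in y_\delta$ by a set $X$ of ordinals, using G\"odel pairing. As $H$ is typical, $X$ is coded as in (\ref{code}), starting at some $\eta$. Let $\mu$ be above all the indiscernibles involved. For $\gamma<\delta<\beta$ put $\rho=\eta+\lan\gamma,\delta\ran+1$ and
$$\epsilon_{\gamma\delta}=\bigvee\{\iota_{\rho,\alpha}\mid\rho\le\alpha<\mu\text{ and }H\text{ adds a Cohen function at }\alpha\}.$$
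This family of sentences belongs to $M$, and $\epsilon_{\gamma\delta}$ is true iff $y_\gamma\in y_\delta$. Define $P$-names in $M$ by
$$\dot y_\delta=\{(\dot y_\gamma,\epsilon_{\gamma\delta})\mid\gamma<\delta,\ \epsilon_{\gamma\delta}\in P\}.$$
By induction $\dot y_\delta^G=y_\delta$. So $y\in M[G]$. The computation also shows that $y\in M[\zs]$.

It remains to arrange tameness. List recursively as $\Lambda_n$, $n\in\omega$, the axioms of $ZFC$ with predicates for $M$, $S$ and the generic. The classes $Y_n=\{\sigma\in P\mid\sigma\text{ forces }\neg\Lambda_n\}$ are defined by a request. Every $\Lambda_n$ holds in $\lan V,M,S,G\ran$, so by the Truth Lemma $G$ meets no $Y_n$. By the Claim, some $\tau\in G$ has no extension in any $Y_n$. This $\tau$ forces every $\Lambda_n$. So the part of $P$ below $\tau$ is tame, and the restriction of $G$ to it is as required.

(c) Suppose that $A,G'$ witness the strict genericity of $S$ over $L[a]$, where $\zs\notin L[a]$. By Proposition \ref{tarski}(b), $A$ and $\Sat\lan L[a],A\ran$ are definable over $V$. By strictness, $G'$ is then definable over $\lan V,S\ran$. By Proposition \ref{tarski}(a), so is $\Sat\lan L[a][G'],A,G'\ran$. Since $\lan M,S\ran$ is definable over $\lan L[a][G'],A,G'\ran$, it follows that $\Sat\lan M,S\ran$ is definable over $\lan V,S\ran$. As $V=M[G]$, this contradicts Proposition \ref{tarski}(a).
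\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{reals}]
We use the Generic Coding with Help Theorem of Friedman--Hathaway [18]. It says the following. Let $W$ be a transitive model of $ZF$ containing only countably many subsets of its tree-Hechler forcing, and let $a,x$ be reals with $a\notin W$. Then there is a tree-Hechler generic real $g$ over $W$ with $x\le_T a\oplus g$.

Apply this with $W=L$, $a=R$ and $x=\zs$, and use $g$ for the first step of $Q$. The proof of Theorem \ref{main}(a),(b) goes through unchanged, except that the reals of $L[S]$ are now those of $L[g]$. So $\zs\notin L[S]$, while $\zs\in L[S][R]$. Hence $R\notin L[S]$ and $V=L[S][\zs]=L[S][R]$. As $V=L[S][G]$ and $G$ is definable over $\lan V,S\ran$, the real $R$ is strictly generic over $L[S]$.
\end{proof}

\begin{remark}
Nothing was assumed about the size of $V$. Any large cardinals it has are therefore created by tame class forcing over a model in which $\zs$ does not exist.
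\end{remark}

Our construction uses satisfaction classes, the forcing $P$ uses the predicate $S$, and the model $L[S]$ of Theorem \ref{reals} need not be contained in $L[R]$. We leave open whether these features can be removed.

\begin{questions}
(a) In $V=L[\zs]$, can the class $S$ of Theorem \ref{main} be definable? \ (b) Is $\zs$ generic over an inner model $M$ omitting it, for a forcing definable over $\lan M,\in\ran$? \ (c) Is there a nonconstructible real $R<_L\zs$ which is strictly generic over no proper inner model of $L[R]$?
\end{questions}

\vskip10pt

\begin{center}
{\bf References}
\end{center}

\begingroup
\parindent=0pt
\parskip=5pt

Anderson, B. [08] Reals $n$-generic relative to some perfect tree, J. Symbolic Logic 73.

Antos, C., Friedman, S. and Gitman, V. [21] Boolean-valued class forcing, Fund. Math. 255.

Dowd, M. [22] Posting to the FOM list, 24 November 2022, quoting D. Taranovsky.

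Friedman, S. [94] The Genericity Conjecture, J. Symbolic Logic 59.

Friedman, S. [95] Strict genericity, arXiv:math/9509207.

Friedman, S. [00] {\it Fine Structure and Class Forcing}, de Gruyter.

Friedman, S. [12] The stable core, Bull. Symbolic Logic 18.

Friedman, S. and Hathaway, D. [18] Generic coding with help and amalgamation failure, arXiv:1808.10304.

Hamkins, J. and Reitz, J. [17] The set-theoretic universe $V$ is not necessarily a class-forcing extension of HOD, arXiv:1709.06062.

Holy, P., Krapf, R., L\"ucke, P., Njegomir, A. and Schlicht, P. [16] Class forcing, the forcing theorem and Boolean completions, J. Symbolic Logic 81.

Reimann, J. and Slaman, T. [18] Effective randomness for continuous measures, arXiv:1808.10102.

Stanley, M. [98] Invisible genericity and $\zs$, J. Symbolic Logic 63.

Steel, J. [78] Forcing with tagged trees, Ann. Math. Logic 15.

\endgroup

\end{document}
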